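# The critical exponent 9/8 for the compressible Navier–Stokes equations: non-uniqueness and loss of compactness in the energy class

Claude

*Autonomous unpublished manuscript*

**Abstract.** The existence theory for three-dimensional compressible viscous fluids rests on the compactness of solutions with bounded energy. The admissible adiabatic exponent has recently been lowered from $\gamma>3/2$ to $\gamma>9/8$. We prove that $9/8$ is sharp. For $1\le\gamma<9/8$, every smooth motion that conserves mass and comes to rest is a strong limit of finite-energy weak solutions with bounded energy, whether or not it satisfies the momentum equation. Moreover, a dense set of initial data admit infinitely many global solutions. These solutions are unforced, have no vacuum, have velocity in $C_tH^1_x$, and satisfy the energy equality.

## 1. Introduction

Let $\Omega$ be $\mathbb T^3=\mathbb R^3/\mathbb Z^3$ or a bounded open subset of $\mathbb R^3$. On the torus, $H^1_0$ means $H^1$. We consider
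$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}S(u), \tag{1}
$$
where $S(u)=\mu(\nabla u+\nabla u^T)+\mu'\operatorname{div}u\,\mathrm{Id}$, $\mu>0$ and $2\mu+3\mu'\ge0$. The energy and dissipation are
$$
E=\int_\Omega\Big(\tfrac12\rho|u|^2+\rho\int_1^\rho\frac{p(z)}{z^2}\,dz\Big)dx,\qquad D(u)=\int_\Omega S(u):\nabla u\,dx .
$$

A *weak solution* has $\rho\ge0$ and, on bounded time intervals, $\rho\in L^\infty_tL^\gamma$, $\sqrt\rho\,u\in L^\infty_tL^2$ and $u\in L^2_tH^1_0$. It satisfies (1) in distributions and the continuity equation in the renormalized sense. It is a *finite-energy* weak solution if it also satisfies the energy inequality. This is the Lions–Feireisl class.

### Known results

Feireisl and Petcu [FP] constructed dissipative martingale solutions of a stochastic Navier–Stokes–Cahn–Hilliard system with pressure growing like $\rho^\gamma$, $\gamma>3$. They indicated an extension to $\gamma>3/2$. That restriction is inherited from (1), and the underlying question is how small $\gamma$ can be.

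For $p=a\rho^\gamma$ in three dimensions, finite-energy weak solutions have been constructed by compactness for:

- $\gamma\ge9/5$, by Lions [L];
- $\gamma>3/2$, by Feireisl, Novotný and Petzeltová [FNP];
- $\gamma>4/3$ on $\mathbb T^3$, by Hong, Peng and Zhu [HPZ];
- $\gamma>9/8$ on $\mathbb R^3$, by Liu and Zhang [LZ].

Every $\gamma>1$ is allowed under spherical symmetry [JZ], and $\gamma=1$ is allowed in two dimensions [PW, Y].

Convex integration has given non-uniqueness for hypo-viscous compressible flow [LQZZ] and, with classical viscosity, from the rest state [N]. A solution that leaves a constant rest state must violate the energy inequality. To my knowledge, neither non-uniqueness nor failure of compactness was known for (1) in the Lions–Feireisl class, for any $\gamma\ge1$.

### Main results

Assume that
$$
p\in C^\infty(0,\infty),\qquad |p(\rho)|\le C(\rho+\rho^\gamma),\qquad 1<\gamma<\tfrac98 . \tag{2}
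$$
This includes the isothermal law $p=a\rho$.

A *motion* is a pair $(\bar\rho,\bar u)$, smooth on $\mathbb R\times\overline\Omega$, that solves the continuity equation, with $\bar\rho>0$, $\bar u(t)\in H^1_0$, and $\bar u=0$ for large $t$. On the torus we also require $\int\bar\rho\bar u\,dx=0$. The momentum equation is not imposed.

**Theorem 1.** *Assume (2) and let $(\bar\rho,\bar u)$ be a motion. For every sufficiently large $E_*$ and every $\varepsilon>0$ there is an initial datum, with $|E(0)-E_*|\le\varepsilon$, that has infinitely many global weak solutions satisfying*
$$
\rho\in C([0,\infty);L^\gamma),\qquad u\in C([0,\infty);H^1_0),\qquad \sqrt\rho\,u\in C([0,\infty);L^2),
$$
$$
E(t)+\int_0^tD(u)\,ds=E(0)\quad\text{for all }t\ge0,
$$
$$
\rho\ge\bar\rho-\varepsilon,\qquad \sup_{t\ge0}\big(\|\rho-\bar\rho\|_{L^\gamma}+\|u-\bar u\|_{H^1}\big)\le\varepsilon .
$$
*If $\bar\rho$ is constant and $\bar u=0$, then every $E_*>E(\bar\rho,0)$ is allowed.*

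**Corollary 2.** *Assume (2), with $p$ nonconstant.*

1. *Finite-energy weak solutions are not unique, even for data whose energy is arbitrarily close to that of equilibrium. The data with infinitely many such solutions are dense in $\{\rho\in L^\gamma:\rho\ge0\}\times H^1_0$.*
2. *There is a sequence of finite-energy weak solutions with bounded energy that converges strongly in $C_t(L^\gamma\times H^1_0)$ to a smooth pair which does not solve (1).*
3. *Every datum with $\rho_0\in C^\infty(\overline\Omega)$, $\rho_0>0$ and $u_0\in C_c^\infty(\Omega)$ has a global weak solution. It satisfies the energy equality between positive times, but its energy may jump upward at $t=0$.*

The range of $\gamma$ is optimal, apart from the endpoint.

**Theorem 3.** *Let $p=a\rho^\gamma$ with $a>0$ and $\gamma>9/8$. Let $(\rho_n,u_n)$ be weak solutions, bounded in the three norms that define a weak solution. For every $\chi\in C_c^\infty((0,\infty)\times\Omega)$,*
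$$
\lim_{K\to\infty}\ \sup_n\iint_{\{|u_n|>K\}}|\chi|\,\rho_n|u_n|^2\,dx\,dt=0 .
$$
*In particular, every strong limit in $C_t(L^\gamma\times H^1_0)$ solves (1).*

Theorem 1 and Corollary 2 are the new results. The estimate behind Theorem 3 is due to Liu and Zhang, who prove it for their approximations on $\mathbb R^3$. Section 5 gives a short local proof for all weak solutions, following their outline, so that both sides of the threshold are established in the same class.

Two questions remain open: the endpoint $\gamma=9/8$, and whether, for $\gamma\le 9/8$, *every* datum has a solution satisfying the energy inequality from $t=0$. Corollary 2 shows that, below $9/8$, the weak formulation and the energy bounds alone cannot supply the compactness used in the existing theory.

The obstruction carries over to the model of [FP], whose free energy is $a\rho^{\gamma-1}+H(c)\log\rho+f^c(c)$. Suppose that $H'$ and the noise coefficients vanish at a pure phase $c_*$. For $c\equiv c_*$ the model is exactly (1), with $p=a(\gamma-1)\rho^\gamma+H(c_*)\rho$. This pressure satisfies (2) when $1<\gamma<9/8$.

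### The mechanism

A blob of mass $M$ and speed $M^{-1/2}$ has unit kinetic energy. If its radius is slightly smaller than $M$, its velocity field is small in $H^1$. Such blobs can replace a positive Reynolds stress. However, their pressure is about $M^{-2\gamma}$, so a force of size $M^{2-2\gamma}$ is needed to hold each one together.

A unit amount of positive stress, concentrated in a ball of radius $\ell$, can exert a force $1/\ell$. We make the stress visit $\ell^{-3}$ such balls in turn, staying for a time $\ell^3$ in each. A hierarchy of auxiliary blobs stores the momentum that this requires. A blob crossing its ball during the visit has speed $\ell^{-2}$, so $M=\ell^4$. The confinement condition $\ell^{8-8\gamma}\ll\ell^{-1}$ is exactly $\gamma<9/8$.

Subsolutions and the construction of wild data come from De Lellis and Székelyhidi [DS]. Concentrated building blocks appear in [BV, MS], moving blobs in [BCD], and concentration in time in [CL]. The new ingredients are the confinement of the pressure and the hierarchy that concentrates the stress while keeping it positive.

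## 2. Reduction to one perturbation step

Assume (2) until Section 5. A *subsolution* on $(t_0,\infty)$ is a triple $(\rho,u,R)$, smooth on $(t_0,\infty)\times\overline\Omega$, with $\rho>0$, $u(t)\in H^1_0$ and $R$ symmetric, such that
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}\big(\rho u\otimes u+p(\rho)\mathrm{Id}-S(u)+R\big)=0 .
$$
We require $R$ to be uniformly positive definite on $[t_1,\infty)\times\Omega$ for every $t_1>t_0$. Its total energy is $\mathcal H=E+\frac12\int\operatorname{tr}R\,dx$.

**Proposition 4.** *There is $\theta=\theta(\gamma)\in(0,1)$ with the following property. Let $(\rho,u,R)$ be a subsolution and let $\varepsilon>0$. Let $J\subset J'\Subset(t_0,\infty)$ be intervals, with $J$ compact and $J'$ open. Then there is a subsolution $(\tilde\rho,\tilde u,\tilde R)$ such that:*

*(i) $(\tilde\rho,\tilde u)=(\rho,u)$ outside a compact subset of $J'\times\Omega$. To the left of $J'$ we have $\tilde R=R$. To the right, $\tilde R=R+c\,\mathrm{Id}$ for a constant $|c|\le\varepsilon$.*

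*(ii) For all $t$,*
$$
\tilde\rho\ge\rho-\varepsilon,\qquad \|\tilde\rho-\rho\|_{L^\gamma}+\|\tilde u-u\|_{H^1}\le\varepsilon,\qquad
\tilde{\mathcal H}(t)-\mathcal H(t)+\int_{t_0}^t\big(D(\tilde u)-D(u)\big)ds=0 .
$$

*(iii) For $t\in J$,*
$$
\int\operatorname{tr}\tilde R\le(1-\theta)\int\operatorname{tr}R,\qquad
\|\sqrt{\tilde\rho}\,\tilde u-\sqrt\rho\,u\|_{L^2}^2\le2\int\operatorname{tr}R .
$$

**Proof of Theorem 1.** We may assume that $\varepsilon<\frac12\inf_{t\ge0}\bar\rho$.

*Step 1: a first subsolution.* Put $f=-\partial_t(\bar\rho\bar u)$. There is a smooth symmetric $N$, vanishing for large $t$, with $\operatorname{div}N=f$. On the torus take $N=\nabla g+\nabla g^T-\operatorname{div}g\,\mathrm{Id}$, where $\Delta g=f$. On a bounded set, extend $f$ smoothly and take $N$ diagonal, with $N_{ii}=\int_0^{x_i}f_i$. Set
$$
R_0=N-\bar\rho\bar u\otimes\bar u-p(\bar\rho)\mathrm{Id}+S(\bar u)+c(t)\mathrm{Id},
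$$
where $c(t)$ is chosen so that $\mathcal H(t)+\int_0^tD(\bar u)=E_*$. For large $E_*$ this gives a subsolution on $(-1,\infty)$. For a constant rest state, $R_0$ is a constant multiple of $\mathrm{Id}$, and it is positive whenever $E_*>E(\bar\rho,0)$.

*Step 2: the datum.* Apply Proposition 4 repeatedly, with $J=\{0\}$, $J'=(-2^{-n-1},2^{-n-1})$ and tolerance $\varepsilon_n$, to pass from $(\rho_n,u_n,R_n)$ to the next iterate. Take $\varepsilon_0$ small and $\varepsilon_{n+1}\le\varepsilon_n/2$. Also require $R_n\ge4\varepsilon_n\mathrm{Id}$ for $t\ge0$.

By (ii), $(\rho_n,u_n)$ converges in $L^\gamma\times H^1_0$, uniformly in time, to a pair $(\rho_*,u_*)$. By (iii), $\int\operatorname{tr}R_n(0)$ tends to zero geometrically and $\sqrt{\rho_n}\,u_n(0)$ converges in $L^2$. Hence $\mathcal H_n(0)$ tends to the energy $E_0$ of $(\rho_*,u_*)(0)$. By (ii), $|E_0-E_*|\le\varepsilon$ if $\varepsilon_0$ is small.

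On $t>2^{-n-1}$, the remaining steps only add constant multiples of $\mathrm{Id}$ to $R_n$, of total size at most $2\varepsilon_n$. So the limit $(\rho_*,u_*,R_*)$ is a subsolution on $(0,\infty)$, and
$$
\mathcal H_*(t)+\int_0^tD(u_*)\,ds=E_0 . \tag{3}
$$

*Step 3: solutions.* Starting from this subsolution, apply Proposition 4 with $J=[2^{-n},2^n]$ and tolerance $2^{-n}\varepsilon'$. The pairs $(\rho_n,u_n)$ converge in $L^\gamma\times H^1_0$, uniformly on $[0,\infty)$, and they all have the same value at $t=0$. By (iii), $R_n\to0$ in $L^1$ and $\sqrt{\rho_n}\,u_n$ converges in $L^2$, locally uniformly for $t>0$.

We can therefore pass to the limit in the equations, in the renormalized continuity equation, and in (3). The limit $(\rho,u)$ is a weak solution with $E(t)+\int_0^tD(u)=E_0$. As $t\downarrow0$, the function $\sqrt\rho\,u$ converges in measure to its initial value, and its $L^2$ norm converges. Hence it converges in $L^2$.

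These solutions tend to $(\rho_*,u_*)$ as $\varepsilon'\to0$. None of them equals $(\rho_*,u_*)$, by (3) and $R_*>0$. So there are infinitely many. ∎

**Proof of Corollary 2.** Let $(\rho_0,u_0)$ be as in part 3, and put $m_0=\rho_0u_0$. On the torus, a Galilean transformation reduces to the case $\int m_0=0$. Choose $\xi\in C_c^\infty(\mathbb R)$, uniformly small, with $\xi(0)=0$ and $\dot\xi(0)=1$. Then
$$
\bar\rho=\rho_0-\xi\operatorname{div}m_0,\qquad \bar\rho\bar u=\dot\xi\, m_0
$$
define a motion with this datum. Part 1 now follows from Theorem 1.

For part 3, omit Step 2. The momentum attains $m_0$ in $L^1$, because it converges in measure and is bounded in $L^{2\gamma/(\gamma+1)}$.

For part 2, take $\bar u=0$ and a time-independent $\bar\rho$ with $\nabla p(\bar\rho)\not\equiv0$, and let $\varepsilon\to0$ in Theorem 1. ∎

## 3. Two lemmas on stresses

Call a compactly supported vector field $f$ *balanced* if $\int f=0$ and $\int x\otimes f$ is symmetric. This property is preserved under $f\mapsto A^{-1}f(x_0+A\,\cdot)$. The divergence of a compactly supported symmetric tensor is balanced.

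The first lemma bounds the negative part of a stress using only the $L^1$ norm of the force.

**Lemma 5.** *Let $I$ be an open interval and $\epsilon>0$. Let $f\in C_c^\infty(I\times B_{2\ell})$ be balanced at each time. There is a symmetric $\Theta\in C_c^\infty(I\times B_{6\ell})$ with*
$$
\operatorname{div}\Theta=f,\qquad \Theta(t,\cdot)\ge-C\ell^{-2}\big(\|f(t)\|_{L^1}+\epsilon\big)\mathrm{Id},
$$
*where $C$ is absolute.*

**Proof.** By scaling, take $2\ell=1$. Choose $g\in C_c^\infty(I\times B_1)$ with $g\ge|f|$ and $\|g(t)\|_1\le\|f(t)\|_1+\epsilon$. For a continuous function $a$ on $S^2$, integration along rays gives
$$
\operatorname{div}\Big(a\big(z/|z|\big)\frac{z\otimes z}{|z|^4}\Big)=\Big(\int_{S^2}a(\omega)\,\omega\,d\omega\Big)\delta_0 .
$$
Let $\chi\in C_c^\infty(B_{1/2})$ be nonnegative and equal to $1$ near $0$. Put
$$
\Theta_1(x)=\frac3{4\pi}\int\chi(z)\Big(g(x-z)+f(x-z)\cdot\frac z{|z|}\Big)\frac{z\otimes z}{|z|^4}\,dz\ \ge0 .
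$$
Then $\operatorname{div}\Theta_1=f+f_1$, where $f_1$ comes from $\nabla\chi$. Thus $f_1$ is balanced, is supported in $B_{3/2}$, and satisfies $\|f_1\|_{C^1}\le C\|g\|_1$.

On the cube $(-\frac32,\frac32)^3$, iterated one-dimensional integration writes any test function of mean zero as the divergence of a compactly supported field. This operation is linear and bounded in each $C^n$. So $f_{1,i}=\partial_jN_{ij}$ for a compactly supported matrix $N$. Since $f_1$ is balanced, $N_{ij}-N_{ji}$ has mean zero. It therefore equals $\partial_kG_{ijk}$, with $G$ antisymmetric in $i,j$. The tensor
$$
(\Theta_2)_{ij}=N_{ij}-\tfrac12\partial_k\big(G_{ijk}-G_{ikj}-G_{jki}\big)
$$
is symmetric. It has divergence $f_1$, because the bracket is antisymmetric in $j,k$. Also $|\Theta_2|\le C\|g\|_1$. Take $\Theta=\Theta_1-\Theta_2$. ∎

From now on $v$ ranges over the six vectors $\pm e_1,\pm e_2,\pm e_3$.

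**Lemma 6.** *There is a positive semidefinite matrix-valued measure $\Gamma$, supported in $\overline B_1$, with*
$$
\operatorname{div}\Gamma=-\sum_vv\,\delta_v,\qquad \Gamma\ge c\,\mathrm{Id}\,dx\ \text{ on }B_{1/8}\quad\text{for some }c>0 .
$$

**Proof.** Take nonnegative radial cutoffs $\psi\in C_c^\infty(B_{1/5})$ and $\chi\in C_c^\infty(B_{1/4})$, equal to $1$ on $B_{1/8}$ and $B_{1/5}$ respectively. For large $C$, the functions
$$
a_v(x)=C\chi(x)\big(\tfrac16+\tfrac12v\cdot x\big)-\tfrac12v\cdot\nabla\psi(x)
$$
are nonnegative. They satisfy $\sum_va_v(x)(v-x)=-\nabla\psi$.

The measure $T_{x,v}=(v-x)\otimes(v-x)\int_0^1\delta_{x+s(v-x)}\,ds$ has divergence $(v-x)(\delta_x-\delta_v)$. Hence
$$
\operatorname{div}\Big(\psi\,\mathrm{Id}+\sum_v\int a_v(x)T_{x,v}\,dx\Big)=-\sum_v\delta_v\int a_v(x)(v-x)\,dx .
$$
By symmetry the last integral equals $c'v$, with $c'>0$ independent of $v$. Divide by $c'$. ∎

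## 4. Proof of Proposition 4

Fix an integer $k>100$ such that
$$
1+(\gamma-1)(8k+391)\le k-10 . \tag{4}
$$
This is possible precisely because $\gamma<9/8$.

Fix $\varphi\in C_c^\infty(J'\times\Omega)$ with $0\le\varphi\le1$ and $\int\varphi\operatorname{tr}R\ge\frac12\int\operatorname{tr}R$ for $t\in J$. Fix a small $\varepsilon_1>0$. Finally let $\lambda$ be a large integer.

Constants in $\lesssim$ and $\approx$ may depend on everything fixed before $\lambda$. The notation $o(1)$ refers to $\lambda\to\infty$. All estimates are uniform in $t$ and in the shifts $\omega_Q$ introduced below. For $1\le j\le k$ put
$$
T=\lambda^{-100},\qquad \ell_j=\lambda^{-j},\qquad \tau_j=T\lambda^{-3(j-1)},\qquad q_j=\delta^{j-1}T,\qquad n=\lfloor10^{-9}\lambda^3\rfloor .
$$
The absolute constant $\delta\in(0,1)$ is chosen in §4.5.

### 4.1 Trees of cells

Divide space into cubes $Q$ of side $\ell_1$, with centres $x_Q$. Give each cube a shift $\omega_Q\in[0,T)$, to be chosen in §4.6. A *root* is a pair $(t_*,Q)$ with $t_*\in\omega_Q+T\mathbb Z$ and $\varphi(t_*,x_Q)\ge\varepsilon_1$. For each root write
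$$
(\varphi R)(t_*,x_Q)=\sigma A^2,\qquad A=A^T>0,\quad\det A=1 .
$$
Then $\sigma^{\pm1}\lesssim1$ and $|A^{\pm1}|\lesssim1$. Put $|x|_A=|A^{-1}x|$.

The root is a node of level $1$, with time $t_*$. For $2\le j\le k$, each node of level $j-1$ has $n$ children of level $j$. Nodes of level at least $2$ are called *cells*. A cell $a$ has a time $t_a$ and a centre $X_a(t)$, which is a trajectory of $u$ for $|t-t_*|\le T$. They are chosen as follows.

- The children of a node with time $t'$ have times $t'+i\tau_j$, for $0\le i<n$.
- At time $t_*$, their centres are $20\ell_j$-separated and lie within $\ell_{j-1}/20$ of the parent's centre, in the norm $|\cdot|_A$. For children of the root, the centres lie instead in the concentric cube $\frac12Q$.

Since $\det A=1$, the lattice $20\ell_jA\mathbb Z^3$ provides enough points when $\lambda$ is large.

For a cell of level $j$ use the coordinates $y=A^{-1}(x-X_a(t))$. Its *domain* and its *core* are, respectively,
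$$
\{|t-t_a|<T/8,\ |y|<6\ell_j\}\qquad\text{and}\qquad\{|t-t_a|\le\tau_j/2,\ |y|\le\ell_j/10\} .
$$
The core of a root is $\{|t-t_*|\le T/2\}\times Q$.

During a time $T$, the flow of $u$ moves points by $O(T)$ and changes distances by a factor $1+O(T)$. For large $\lambda$ this gives three facts.

**(T1)** Two cells have disjoint domains unless one is an ancestor of the other. The domains of the descendants of a level-$j$ cell lie in its region $|y|\le\ell_j/10$.

**(T2)** The time $t_a$ is within $\tau_i/8$ of the time of the level-$i$ ancestor of $a$. So the part of the domain of $a$ where $|t-t_a|\le\tau_i/8$ lies in the core of that ancestor.

**(T3)** The times of the level-$j$ cells over a cube $Q$ are distinct points of $\omega_Q+\tau_j\mathbb Z$.

For a cell of level $j$ we abbreviate
$$
\ell=\ell_j,\qquad q=q_j,\qquad\tau=\tau_{j-1}=\lambda^6T\ell^3,\qquad\Delta=\tau+|t-t_a| .
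$$
At a given time, $\sum_a$ runs over the cells with $|t-t_a|<T/8$. There are $O(\lambda^3)$ cubes, and $T\ell_j^3/\tau_j=\lambda^{-3}$. Hence (T3) gives
$$
\sum_a\frac{T\ell^3}{\Delta}\lesssim\log\lambda . \tag{5}
$$

### 4.2 Parameters of a cell

Each cell carries six blobs of mass $\sigma M$. In the $y$ coordinates they have radius $r(t)$ and centres $L(t)v$. They are compressed from radius $r_0$ to radius $r_1$, move with speed at most $V=T\ell^2/M$, and then expand again. The parameters are:

| level | $M$ | $r_0$ | $r_1$ | $V$ |
|---|---|---|---|---|
| $2\le j\le100$ | $\lambda^{-3j-13}$ | $\lambda^{-j-4}$ | $\lambda^{-j-4}$ | $\lambda^{j-87}$ |
| $100<j<k$ | $\lambda^{-3j-211}$ | $\lambda^{-j-70}$ | $\lambda^{-2j-229}$ | $\lambda^{j+111}$ |
| $j=k$ | $q\ell\tau\approx\lambda^{-4k-194}$ | $\lambda^{-k-70}$ | $\lambda^{-4k-195}$ | $\approx\lambda^{2k+94}$ |

In every row,
$$
q\ell\tau\le M\lesssim\lambda^{-1}r_0^3,\qquad r_1\le r_0\le\lambda^{-4}\ell,\qquad r_1V^2\lesssim\lambda^{-7},\qquad r_1V\lesssim\lambda^{-91}, \tag{6}
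$$
and
$$
M^\gamma r_1^{2-3\gamma}\lesssim\lambda^{-10}\ell^{-1}. \tag{7}
$$
To check (7), note that in the first row its left side is at most $r_1^2$. In the second row, its exponent in base $\lambda$ is $18-j+(\gamma-1)(3j+476)\le j-10$. In the third row, (7) is (4).

For $j>100$, using $\tau=\lambda^{-3j-94}$, we also have
$$
r_0/T+r_1/\tau\lesssim\lambda^{-4}V . \tag{8}
$$

*Position.* Fix a smooth even $b\ge0$ with $\int b=1$, positive exactly on $(-1,1)$. Write $b_s=s^{-1}b(\cdot/s)$. Define $L$ by $L=\ell$ for early times and
$$
M\ddot L=q\ell^2\,(b_{\tau_j}-b_{\tau/16})(t-t_a). \tag{9}
$$
The right side has zero mean and zero first moment, so $L=\ell$ for $|t-t_a|\ge\tau/16$. Moreover
$$
|\dot L|\le\frac{q\ell^2}M\le V,\qquad|L-\ell|\le\frac\ell{16},\qquad\int\dot L^2\,dt\ge c\,\tau\Big(\frac{q\ell^2}M\Big)^2, \tag{10}
$$
with $c>0$ absolute. The second bound uses $M\ge q\ell\tau$. The third follows by integrating over $\tau_j\le t-t_a\le\tau/32$.

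*Radius.* For $j\le100$ let $r\equiv r_0$. For $j>100$ define $\alpha$ by $r_1=r_0(\tau/T)^\alpha$; it does not depend on $\lambda$. Choose a smooth $r(t)\in[r_1,r_0]$ that equals $r_1$ for $|t-t_a|\le\tau$, equals $r_0$ for $|t-t_a|\ge T/16$, and satisfies, for $|t-t_a|<T/8$,
$$
r\approx r_0(\Delta/T)^\alpha,\qquad|\dot r|\lesssim r/\Delta,\qquad|\ddot r|\lesssim r/\Delta^2 .
$$
For example, let $\log r$ be a smoothed piecewise linear function of $\log|t-t_a|$.

Put $N=|\dot L|+|\dot r|+\ell$ and $F=\lambda^{-4}T\ell^2/\Delta$. We claim that, for $|t-t_a|<T/8$,
$$
r_0\ell+rN+M^\gamma r^{2-3\gamma}+M|\ddot r|+M\dot r^2/r\lesssim F, \tag{11}
$$
$$
r_0\ell^2+rN^2\lesssim\lambda^{-1}T\ell^3/\Delta,\qquad rN\lesssim1 . \tag{12}
$$

The terms $r_0\ell$, $r\ell$, $r_0\ell^2$ and $r\ell^2$ are covered by (6) and $\Delta\lesssim T$. Where $\dot L\ne0$, we have $r=r_1$, $F\approx\lambda^{-10}\ell^{-1}$ and $T\ell^3/\Delta\approx\lambda^{-6}$. So (6) also covers the terms containing $\dot L$.

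Each remaining inequality compares two powers of $\Delta$, so it suffices to check it at $\Delta=\tau$ and $\Delta=T$. The terms with $\dot r$ or $\ddot r$ occur only for $j>100$.

- For $M^\gamma r^{2-3\gamma}$, use (7) at $\tau$ and $M\lesssim r_0^3$ at $T$.
- We have $r|\dot r|\lesssim r_0^2/\Delta=\lambda^{-40}T\ell^2/\Delta$. Also $r^2/\Delta\lesssim1$ at both endpoints.
- The inequality $Mr/\Delta^2\lesssim F$ is equivalent to $r/\Delta\lesssim\lambda^{-4}V$, which is (8).
- For $r\dot r^2\lesssim r^3/\Delta^2$, use $r_0^3/T^2=\lambda^{-10}\ell^3$ and $r_1^3/\tau^2\lesssim r_1V^2$.

This proves the claim.

### 4.3 The new density and velocity

Let $\eta(y)=c\exp(-1/(1-|y|^2))$ on $B_1$, extended by zero, with $\int\eta=1$. Put $\eta_r=r^{-3}\eta(\cdot/r)$. In a cell with centre $X$, define the blobs, the holes from which their mass is taken, and their velocities:
$$
\beta_v=\sigma M\eta_r(y-Lv),\qquad h_v=\sigma M\eta_{r_0}(y-\ell v),
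$$
$$
Y_v=X+LAv,\qquad W_v=\dot Y_v+\frac{\dot r}r(x-Y_v).
$$
Both $(\beta_v,W_v)$ and $(h_v,\dot X)$ solve the continuity equation. They coincide for $|t-t_a|\ge T/16$. Summing over all cells and all $v$, set
$$
\tilde\rho=\rho+\sum(\beta_v-h_v),\qquad
\tilde\rho\tilde u=\rho u+\sum(\beta_vW_v-h_v\dot X),\qquad w=\tilde u-u .
$$
The continuity equation holds exactly, since it is linear in density and momentum.

The supports of $\beta_v$ and $h_v$ lie in $|y-\ell v|<\ell/8$. By (T1), at most one pair $(\beta,h)=(\beta_v,h_v)$ is present at any point. By (6), $h\lesssim\lambda^{-1}$. Hence $\tilde\rho\ge\rho-o(1)$ and $\tilde\rho\approx1+\beta$. Also
$$
\tilde\rho w=\beta(W-u)-h(\dot X-u),
$$
where $|W-u|\lesssim N$ on the blob and $|\dot X-u|\lesssim\ell$ throughout the domain.

For every $s\in(0,1)$ we have $|\nabla\eta|\le C_s\eta^{1-s}$. Since $M/r^3$ is bounded by a fixed power of $\lambda$, a small $s$ gives $|\nabla\beta|\lesssim\lambda^{1/4}\tilde\rho/r$. Write $\mathbf 1_\beta$ and $\mathbf 1_h$ for the indicators of the supports. Then
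$$
|w|+|\nabla w|\lesssim\lambda^{1/4}\Big(\frac Nr\mathbf 1_\beta+\frac\ell{r_0}\mathbf 1_h\Big). \tag{13}
$$
From (5), (11) and (12) we obtain
$$
\|w\|_{H^1}^2\lesssim\lambda^{1/2}\sum_a(rN^2+r_0\ell^2)=o(1),\qquad
\|\tilde\rho-\rho\|_{L^\gamma}^\gamma\lesssim\sum_aM^\gamma r^{3-3\gamma}\lesssim\sum_a\ell F=o(1). \tag{14}
$$

On the support of a pair $(\beta,h)$ define the error stresses
$$
Z^0=\tilde\rho\tilde u\otimes\tilde u-\rho u\otimes u-\beta W\otimes W+h\dot X\otimes\dot X,\qquad
Z=Z^0+\big(p(\tilde\rho)-p(\rho)\big)\mathrm{Id}-S(w).
$$
Expanding around $u$ gives
$$
Z^0=\tilde\rho\,w\otimes w-\beta(W-u)^{\otimes2}+h(\dot X-u)^{\otimes2}. \tag{15}
$$
Now substitute the formula for $w$. The coefficient of $(W-u)^{\otimes2}$ becomes $-\beta(\rho-h)/\tilde\rho$, which is bounded. The other coefficients are bounded too. Thus $|Z^0|\lesssim N^2\mathbf 1_\beta+\ell^2\mathbf 1_h$.

Also $|p(\tilde\rho)-p(\rho)|\lesssim1+\beta^\gamma$. With (11)–(13), these bounds give
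$$
|Z^0|+|Z|\lesssim\lambda^{1/4}F\,\big(r^{-2}\mathbf 1_\beta+r_0^{-2}\mathbf 1_h\big). \tag{16}
$$
Let $Z_a$ be the sum of the six errors $Z$ of the cell $a$.

### 4.4 The new stress

The inertial force of a cell is
$$
\begin{aligned}
f_a&=\sum_v\Big[\partial_t(\beta_vW_v-h_v\dot X)+\operatorname{div}\big(\beta_vW_v^{\otimes2}-h_v\dot X^{\otimes2}\big)\Big]\\
&=\ddot L\sum_v\beta_vAv+\ddot X\sum_v(\beta_v-h_v)+\frac{\ddot r}r\sum_v\beta_v\,(x-Y_v).
\end{aligned}\tag{17}
$$
Each of the three terms is balanced, because $\eta$ is radial and $\sum_vv=0$. Since $|\ddot X|\lesssim1$, the last two have $L^1$ norm $\lesssim M+M|\ddot r|\lesssim F$.

We need a symmetric tensor $R_a$, supported in the domain of $a$, with
$$
f_a+\operatorname{div}(Z_a+R_a)=0 . \tag{18}
$$
It is built from three pieces.

*The concentrated stress.* With $\Gamma$ from Lemma 6, put
$$
G_a=\sigma q\ell^2\,b_{\tau_j}(t-t_a)\;A\Big(L\int\eta_r(y-Ly')\,d\Gamma(y')\Big)A\ \ge0 .
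$$
Its divergence is $-\sigma q\ell^2b_{\tau_j}(t-t_a)\sum_v\eta_r(y-Lv)Av$. By (9), this cancels the part of $f_a$ containing $b_{\tau_j}$. By Lemma 6, (6) and (10),
$$
G_a\ge c_1\frac{q_j}{\tau_j}\,\sigma A^2\quad\text{on the core of }a, \tag{19}
$$
with an absolute constant $c_1\in(0,\frac12]$.

*A majorant for the error.* By (16), there is a smooth scalar $\Pi_a$ with
$$
\Pi_a\mathrm{Id}\ge Z_a,\qquad\|\nabla\Pi_a(t)\|_{L^1}\lesssim\lambda^{1/4}F .
$$
It is a sum of bumps of radii $2r$ and $2r_0$, cut off in time. It is compactly supported in $\{|t-t_a|<T/8,\ |y|<2\ell\}$.

*The remaining force.* The field $g_a=f_a+\operatorname{div}G_a+\nabla\Pi_a$ is balanced and supported in $|y|<2\ell$. It satisfies
$$
\|A^{-1}g_a\|_{L^1}\le6\sigma q\ell^2\,b_{\tau/16}(t-t_a)+O(\lambda^{1/4}F).
$$
Apply Lemma 5 to $-A^{-1}g_a$ in the $y$ coordinates, and multiply the resulting tensor by $A$ on both sides. This gives $\Theta_a$, supported in the domain of $a$, with $\operatorname{div}\Theta_a=-g_a$. For large $\lambda$,
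$$
\Theta_a\ge-\Big(C_1\frac{q_j}{\tau_{j-1}}\mathbf 1_{\{|t-t_a|\le\tau/16\}}+\lambda^{-7/2}\frac T\Delta\Big)\sigma A^2 . \tag{20}
$$
Here $C_1$ is absolute. In particular, it does not depend on the eccentricity of $A$.

The tensor $R_a=G_a+(\Pi_a\mathrm{Id}-Z_a)+\Theta_a$ satisfies (18). Hence $(\tilde\rho,\tilde u)$ satisfies the subsolution equations with the stress
$$
R^\sharp=R+\sum_aR_a .
$$

### 4.5 Positivity

Fix $\delta\in(0,1)$ with $C_1\delta\le c_1/2$. Each node of level $i$ contributes at least $c_1(q_i/\tau_i)\sigma A^2$ to $R^\sharp$ on its core. We call this amount its *supply*. For a cell this is (19). For a root the supply comes from $R$ itself, since $q_1=\tau_1$ and $R\ge\frac12\sigma A^2$ on the core when $\lambda$ is large.

The only possibly negative terms in $R^\sharp$ are the $\Theta_a$. Fix a point $(t,x)$. By (T1), it lies in the domain of at most one cell $a$ of each level $j$.

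If the first term in (20) is nonzero, then by (T2) the point lies in the core of the parent of $a$. By the choice of $\delta$, this term is at most half of the parent's supply.

For the second term, let $i\le j-1$ be the largest index with $|t-t_a|\le\tau_i/8$. By (T2), the point lies in the core of the level-$i$ ancestor. Also $\Delta\ge\lambda^{-3}\tau_i/8$, by maximality if $i<j-1$, and because $\Delta\ge\tau_{j-1}$ otherwise. So the second term is at most $8\lambda^{-1/2}(T/\tau_i)\sigma A^2$. This is $o(1)$ times that ancestor's supply.

Each node is charged by at most one term of the first kind and at most $k$ terms of the second kind. For large $\lambda$, at most three quarters of each supply is used. Therefore
$$
R^\sharp\ge\tfrac14R . \tag{21}
$$

### 4.6 Energy

Multiply (18) by $x-X$ and integrate. Using (17) and $\sum_v|Av|^2=2\operatorname{tr}A^2$, we find
$$
\int\operatorname{tr}(R_a+Z_a)=\int(x-X)\cdot f_a=2\sigma\operatorname{tr}(A^2)\,ML\ddot L+O(Mr|\ddot r|).
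$$
By (5), (11) and (16),
$$
\|Z^0\|_{L^1}+\|Z\|_{L^1}+\sum_a\big(M+Mr|\ddot r|+M\dot r^2\big)=o(1).
$$
Here we also used $M\lesssim r_0^3\lesssim\ell F$.

Define, with sums over the cells of one tree,
$$
\kappa(s)=2\sum M\dot L^2(t_*+s),\qquad e(s)=2\sum M\frac{d}{dt}(L\dot L)(t_*+s).
$$
These functions are the same for all trees, and they are supported in $|s|\le T/2$. By (9) and (10),
$$
M\dot L^2+ML|\ddot L|\le Cq\ell^3\big(\tau_j^{-1}\mathbf 1_{\{|t-t_a|\le\tau_j\}}+\tau^{-1}\mathbf 1_{\{|t-t_a|\le\tau\}}\big).
$$
Summing with (T3) gives
$$
\kappa+|e|\lesssim\lambda^{-3},\qquad\int e\,ds=0 . \tag{22}
$$
At level $k$ we have $M=q\ell\tau$. So (10) yields
$$
\int\kappa\,ds\ge c\,n^{k-1}q_k\ell_k^3\ge\theta_0T\lambda^{-3}, \tag{23}
$$
where $\theta_0\in(0,1)$ depends only on $k$, and hence only on $\gamma$.

By (22), $\sum_aM\dot L^2\lesssim1$. On a blob, $W_v-u=\dot LAv+O(|\dot r|+\ell)$. Taking the trace in (15) and using the Cauchy–Schwarz inequality, we conclude that $\int\tilde\rho|w|=o(1)$ and
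$$
\begin{aligned}
\int\tilde\rho|w|^2&=\sum_{(t_*,Q)}(\varphi\operatorname{tr}R)(t_*,x_Q)\,\kappa(t-t_*)+o(1),\\
\int\tilde\rho|w|^2+\int\operatorname{tr}(R^\sharp-R)&=\sum_{(t_*,Q)}(\varphi\operatorname{tr}R)(t_*,x_Q)\,e(t-t_*)+o(1).
\end{aligned}\tag{24}
$$

*Choice of the shifts.* Take the $\omega_Q$ independent and uniformly distributed on $[0,T)$. Taking expectations replaces $\sum_{t_*}$ by $T^{-1}\int dt_*$. By (22) and (23), the first sum in (24) has expectation at least
$$
\theta_0\int\varphi\operatorname{tr}R\,dx-C\varepsilon_1-o(1).
$$
The second has expectation at most $C\varepsilon_1+o(1)$ in absolute value. The error $C\varepsilon_1$ comes from omitting the points where $\varphi<\varepsilon_1$, and $C$ does not depend on $\varepsilon_1$.

For fixed $t$, each sum consists of $O(\lambda^3)$ independent variables, one for each cube, of size $O(\lambda^{-3})$. By Hoeffding's inequality, it deviates from its expectation by more than $\lambda^{-1}$ with probability at most $2e^{-c\lambda}$. Both sums vanish outside a bounded time interval, and their Lipschitz constants in $t$ are bounded by a power of $\lambda$. A union bound over polynomially many times therefore gives shifts for which both deviations are $o(1)$ at all times. For these shifts and large $\lambda$,
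$$
\int\tilde\rho|w|^2\ge\theta_0\int\varphi\operatorname{tr}R-C\varepsilon_1,\qquad
\Big|\int\tilde\rho|w|^2+\int\operatorname{tr}(R^\sharp-R)\Big|\le C\varepsilon_1 . \tag{25}
$$

*Conclusion.* The internal energy density is continuous in $\rho$ and is $O(1+\rho^\gamma)$. By (14) and $\int\tilde\rho|w|=o(1)$,
$$
E(\tilde\rho,\tilde u)-E(\rho,u)=\tfrac12\int\tilde\rho|w|^2+o(1),\qquad
\|\sqrt{\tilde\rho}\,\tilde u-\sqrt\rho\,u\|_{L^2}^2=\int\tilde\rho|w|^2+o(1).
$$
Consider the smooth function
$$
d(t)=E(\tilde\rho,\tilde u)-E(\rho,u)+\tfrac12\int\operatorname{tr}(R^\sharp-R)+\int_{t_0}^t\big(D(\tilde u)-D(u)\big)ds .
$$
By (14) and (25), $|d|\le C\varepsilon_1$. It vanishes to the left of $J'$ and is constant to the right. Set
$$
\tilde R=R^\sharp-\frac{2d(t)}{3|\Omega|}\,\mathrm{Id}.
$$
This leaves the equations unchanged and gives the exact identity in (ii).

Choose $\varepsilon_1$ small and then $\lambda$ large. By (21), $\tilde R\ge R/8$. The rest of (i) and (ii) follows from §4.3. The first inequality in (iii), with $\theta=\theta_0/4$, follows from (25) and the choice of $\varphi$. The second follows from (25) and $R^\sharp\ge0$. ∎

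## 5. Proof of Theorem 3

As in [LZ], we combine a projected determinant estimate with a bound on the volume swept out by large momentum. The determinant estimate goes back to Serre [S].

Drop the index $n$. We may assume that $0\le\chi\le1$ and that $\chi$ is supported over a small ball, so that we can work in $\mathbb R\times\mathbb R^3$. Replace $p$ by $p+1$ and, if necessary, decrease $\gamma$. Then $p\gtrsim\rho+\rho^\gamma$ with $9/8<\gamma\le5/4$.

Let $m=\rho u$. For $0<r\le\frac12$ write $f_r=\eta_r*(\chi f)$, with convolution in $x$. Constants now depend only on $\chi$, the coefficients and the energy bounds.

*Projection.* For $|U|\le1$ put
$$
\mathbb A=\rho(u-U)^{\otimes2}+p\,\mathrm{Id},\qquad\langle f\rangle(y)=\int f(t,y+tU)\,dt .
$$
The equations give $(\partial_t+U\cdot\nabla)(m-\rho U)+\operatorname{div}(\mathbb A-S)=0$. Hence
$$
\operatorname{div}\langle\chi\mathbb A\rangle=\operatorname{div}\langle\chi S\rangle+g,\qquad\|g\|_{L^1}\lesssim1 . \tag{26}
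$$
We have $\widehat{\langle f\rangle}(\xi)=\hat f(-U\cdot\xi,\xi)$. Plancherel's theorem then gives the averaging estimate
$$
\int_{|U|\le1}\|\langle f\rangle\|_{\dot H^{1/2}}^2\,dU\lesssim\|f\|_{L^2}^2 .
$$
Fix $U$ with $\|\langle\chi S\rangle\|_{\dot H^{1/2}}\lesssim1$.

*Swept volume.* The momentum equation gives $\|(\partial_t+U\cdot\nabla)m_r\|_{L^1}\lesssim1/r$. So, for $\Lambda\ge1$, the bounded open set
$$
G=\{y:\ |m_r(t,y+tU)|>\Lambda\text{ for some }t\}
$$
satisfies $|G|\lesssim(r\Lambda)^{-1}$.

*Determinant estimate.* Suppose that $G$ is nonempty. By the theorems of Brenier [B] and McCann [M], there is a convex $\Phi$ on $\mathbb R^3$ with $|\nabla\Phi|\le1$, such that the absolutely continuous part of $D^2\Phi$ has determinant $|B_1|/|G|$ almost everywhere in $G$.

Let $\psi$ be a fixed cutoff, equal to $1$ on a large ball. The field $\psi\nabla\Phi$ is bounded in $BV\cap L^\infty$, so its squared $L^2$ modulus of continuity is $O(|h|)$. This gives $\|\eta_r*(\psi\nabla\Phi)\|_{H^{1/2}}^2\lesssim\log(1/r)$. Test (26) with $\eta_r*\nabla\Phi$ and use the arithmetic–geometric mean inequality:
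$$
|G|^{-1/3}\int_G\big(\det\langle\mathbb A_r\rangle\big)^{1/3}\lesssim\int\langle\mathbb A_r\rangle:dD^2\Phi\lesssim\log(1/r).
$$
Since $\det^{1/3}$ is concave and homogeneous of degree one on positive matrices,
$$
\iint_{\{|m_r|>\Lambda\}}(\det\mathbb A_r)^{1/3}\lesssim(r\Lambda)^{-1/3}\log(1/r). \tag{27}
$$

By Jensen's inequality, $p_r\gtrsim\rho_r+\rho_r^\gamma$. Also $|m_r|^2/\rho_r\le(\rho|u|^2)_r\lesssim r^{-3}$. Therefore
$$
\det\mathbb A_r\ge p_r^2\big(p_r+(\rho|u-U|^2)_r\big)\gtrsim\rho_r^{2\gamma-1}|m_r|^2\gtrsim r^{6\gamma-3}|m_r|^{4\gamma}.
$$
Put $s=(4\gamma+1)/3\le2$. Then (27) gives
$$
\Lambda^s\,|\{|m_r|>\Lambda\}|\lesssim r^{2/3-2\gamma}\log(1/r).
$$
The function $m_r$ has bounded support and satisfies $|m_r|\lesssim r^{-3}$. Hence $\|m_r\|_{L^s}^s\lesssim r^{2/3-2\gamma}\log^2(1/r)$. By Young's inequality,
$$
\|\eta_r*m_r\|_{L^s_tL^2_x}\lesssim r^{-1+\alpha_0}\log^2(1/r),\qquad\alpha_0=\frac{8\gamma-9}{2(4\gamma+1)}>0 .
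$$
Since $\hat\eta\ge\frac12$ on the unit ball, summing over dyadic $r$ shows that $\chi m$ is bounded in $L^s_tH^{-1+\alpha}$ for $0<\alpha<\alpha_0$.

*Conclusion.* Pair $\chi m$ with bounded truncations of $u_K=(1-K/|u|)_+u$, and use monotone convergence. We have $\|u_K\|_{H^1}\lesssim\|u\|_{H^1}$ and $\|u_K\|_{L^2}\lesssim K^{-2}\|u\|_{H^1}^3$. Interpolation gives, for almost every $t$,
$$
\int_{\{|u|>2K\}}\chi\rho|u|^2\,dx\lesssim K^{-2\alpha}\,\|\chi m\|_{H^{-1+\alpha}}\,\|u\|_{H^1}^{1+2\alpha}.
$$
As $K\to\infty$, the right side tends to zero in measure in $t$, uniformly over the family. The left side is bounded by the energy. This proves the first assertion.

Along a strongly convergent sequence, $\rho_nu_n\otimes u_n$ therefore converges in $L^1_{\rm loc}$. The other terms in (1) pass to the limit directly. ∎
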